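\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Cof}{Cof}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\OF}{{\Omega_F}}
\newcommand{\OS}{{\Omega_S}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\bD}{\mathbb D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
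\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The energy criterion in fluid-structure interaction]{Global existence and the energy criterion of stability in compressible fluid-structure interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a nonlinearly elastic body in a compressible viscous fluid under conservative loads. The interface moves and the solid has no damping. For unloaded homogeneous bodies of every smooth shape, we prove that small data give global classical solutions that converge to rest. No shocks form and no pressure waves persist. This is a special case of the main result: for analytic materials, an equilibrium that satisfies coercivity and non-trapping conditions is stable if and only if it is a local minimizer of the potential energy. The second variation is allowed to be degenerate.
\end{abstract}
\maketitle

\section{Introduction}

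An elastic body moving in a compressible viscous fluid inside a rigid container $\Omega\subset\R^3$ obeys
\begin{equation}\label{sys}
\left\{\begin{array}{rcll}
\dot\rho+\Div(\rho u)&=&0&\text{in }\OF(t),\\
\rho(\dot u+(u\cdot\nabla)u)-\Div\sigma(u,\rho)&=&-\rho\nabla\Psi&\text{in }\OF(t),\\
(\sigma(u,\rho)\circ X)\Cof(\nabla X)n&=&DW(x,\nabla\xi)n&\text{on }\Gamma,\\
u\circ X&=&\dot\xi&\text{in }\OF\cup\Gamma,\\
u&=&0&\text{on }\partial\Omega,\\
\varrho\ddot\xi-\Div DW(x,\nabla\xi)&=&-D\Phi(x,\xi)&\text{in }\OS,
\end{array}\right.
\end{equation}
with $\xi(0)=\xi_0$ and $\dot\xi(0)=\xi_1$. The container is a bounded smooth domain. The solid has a smooth reference configuration $\OS\Subset\Omega$ with boundary $\Gamma$ and exterior normal $n$, and $\OF=\Omega\setminus\overline\OS$ is connected. The map $X=\mathrm{Id}+\xi$ gives the position of all particles. It is continuous across $\Gamma$ and fixes $\partial\Omega$, and $\OF(t)=X(t,\OF)$. The fluid has density $\rho$, velocity $u$ and stress
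\[
\sigma(u,\rho)=\bS(\nabla u)-p(\rho)I,\qquad \bS(G)=\nu(G+G^T)+\nu'(\tr G)I,
\]
where $\nu>0$, $2\nu+3\nu'>0$ and $p'>0$. The solid has a positive density $\varrho\in C^\infty(\overline\OS)$ and a stored energy $W(x,G)$. The functions $\Psi$ and $\Phi$ are potentials of loads such as gravity, and $D$ is the derivative in the second variable.

We take $p$ analytic on $(0,\infty)$ and $\Psi$ analytic near $\overline\Omega$. The functions $W$ and $\Phi$ are smooth, and analytic in the second variable: they extend smoothly to the product of $\overline\OS$ and a complex neighbourhood of $0$, holomorphically in that variable.

The equilibrium under study, which may be highly stressed, serves as the reference configuration. Thus $\xi=0$, $u=0$, $\rho=\bar\rho$ solves \eqref{sys}. We assume that $\bar\rho$ is a positive smooth function on all of $\overline\Omega$ with $\nabla\bar p+\bar\rho\nabla\Psi=0$, where $\bar p=p(\bar\rho)$. Fluid particles are labelled so that $(\rho\circ X)\det\nabla X=\bar\rho$. A perturbation of the density with the same total mass is then part of $\xi_0$.

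The question is whether the viscosity of the fluid, which reaches the solid only through its surface, keeps solutions smooth and brings them to rest. Disser and Luckas \cite{DL} treated it for an incompressible fluid, a linearly elastic solid and a frozen interface. They proved that small solutions are global and converge, up to rigid motions and a static deformation, either to rest or to an undamped \emph{pressure wave}. For a nonlinear solid regularity is at stake as well, since already an undamped nonlinear string breaks down from arbitrarily small data \cite{KM}.

We answer the question for the full system \eqref{sys}. For a class of equilibria that we call \emph{good}, Theorem~\ref{main} shows that
\begin{equation}\label{crit}
\text{the equilibrium is stable}\iff\text{it is a local minimizer of the potential energy.}
\end{equation}
Here stability includes the global existence of classical solutions. In the stable case each small solution converges to a single equilibrium $\xi_\infty$, with
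\begin{equation}\label{conv}
\|\xi(t)-\xi_\infty\|_{H^4}+\|\dot\xi(t)\|_{H^4}\le C(1+t)^{-\alpha}
\end{equation}
in both phases. An unloaded homogeneous body with a positive elasticity tensor is good and stable, whatever its shape and anisotropy (Corollary~\ref{cor}).

\subsection{Related works and comparison with earlier results}

\subsubsection{Results on system \eqref{sys}}
Local strong solutions were constructed for linear solids in \cite{BG1,KT,KLT} and for the Saint Venant--Kirchhoff solid in \cite{BG2}. Weak solutions up to a collision exist for viscoelastic solids with a second-gradient energy \cite{BKS}. We know of no earlier global existence result for \eqref{sys}, even for a linear solid and small data.

\subsubsection{Results for incompressible fluids}
For a quasilinear solid, local existence is due to Coutand and Shkoller \cite{CS}. The global results for strong solutions with a moving interface that we know of concern solids described by a linear wave equation. This equation is damped in \cite{KO} and in \cite{IK}, where curved interfaces are treated. In the work of Coutand \cite{Co} it is undamped and the interface is nearly flat.

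Pressure waves go back to Avalos and Triggiani \cite{AT} and are tied to Schiffer's overdetermined problem \cite{Di}. They exist in a linearly elastic ball, also when the interface is free \cite{DL}. Hence Corollary~\ref{cor} would be false for an incompressible fluid, and we make no claim about that case.

\subsubsection{Results on the energy criterion}
The equivalence \eqref{crit} is the working rule of elastic stability theory. The difficulty of justifying it in three-dimensional nonlinear elasticity is discussed by Koiter \cite{Ko} and Ball \cite{Ba}. Potier-Ferry \cite{PF} proved that a positive second variation gives stability if the solid is viscoelastic throughout. For analytic gradient flows in finite dimensions, \eqref{crit} is a theorem of Absil and Kurdyka \cite{AK}.

\subsection{Further discussion}
The pressure of a compressible fluid at rest cannot change in time. If the fluid rests, the velocity of the solid therefore has zero Dirichlet and Neumann data, and in a non-trapping body it must vanish. Theorem~\ref{obs} makes this quantitative. It bounds the $H^4$ norm of the velocity by the square root of the recent dissipation, raised to a power that tends to $1$ as the time regularity increases. A {\L}ojasiewicz--Simon inequality tolerates this small loss and bounds the length of the trajectory. The length in turn controls all higher norms.

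Several tools are borrowed. The multiplier is that of Rellich and Morawetz. Trading regularity for decay is familiar from linear transmission problems \cite{ZZ,BS} and from viscous surface waves \cite{GT}. The damping of the density is due to Matsumura and Nishida \cite{MN}; we obtain it, together with that of the interface, by a spectral argument. Gradient inequalities were brought to evolution equations by Simon \cite{Si}, and were applied to damped waves in \cite{HJ}. Differentiating in time to construct local solutions follows \cite{DH}.

Section~\ref{secloc} contains the local theory and Section~\ref{secmain} states the main result. Section~\ref{secest} provides estimates on long time intervals, and Section~\ref{secproof} completes the proof. Quoted results are collected in the Appendix.

\section{Local existence of solutions}\label{secloc}

We first write \eqref{sys} as one equation on $\Omega$. Let $\psi(\rho)=\rho\int_1^\rho p(s)s^{-2}ds$, so that $\rho\psi'-\psi=p$ and $\psi''=p'/\rho>0$. For $x\in\OF$ set
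\[
\varrho=\bar\rho,\qquad W(x,G)=\det(I+G)\,\psi\Big(\frac{\varrho(x)}{\det(I+G)}\Big),\qquad \Phi(x,z)=\varrho(x)\Psi(x+z).
\]
With $J=\det\nabla X$, this gives $DW(x,\nabla\xi)=-p(\varrho/J)\Cof\nabla X$ in $\OF$. The potential energy and the viscous form are
\[
\cV(\xi)=\int_\Omega W(x,\nabla\xi)+\Phi(x,\xi),\qquad
\la\cB(\xi)y,\phi\ra=\int_\OF J\,\bS(\nabla y\,\nabla X^{-1}):(\nabla\phi\,\nabla X^{-1}).
\]
We have $\cV'(0)=0$, and we add a constant to $W$ in $\OS$ so that $\cV(0)=0$. In Lagrangian coordinates, system \eqref{sys} with its interface conditions reads
\begin{equation}\label{eq}
\varrho\ddot\xi+\cB(\xi)\dot\xi+\cV'(\xi)=0\quad\text{in }H^{-1}(\Omega),\qquad \xi(t)\in H^1_0(\Omega).
\end{equation}
Throughout, $v=\dot\xi$, $\cA=\cV''$, $\cA_0=\cA(0)$ and $\cB_0=\cB(0)$. The energy balance is
\begin{equation}\label{energy}
E=\tfrac12\int_\Omega\varrho|v|^2+\cV(\xi),\qquad \dot E=-\la\cB(\xi)v,v\ra .
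\end{equation}
We always assume that the body is linearly stable when its whole surface is clamped:
\begin{equation}\label{clamp}
\la\cA_0w,w\ra\ge c\|w\|_{H^1(\OS)}^2\qquad\text{for }w\in H^1_0(\OS).
\end{equation}

The norms of $H^s(\OF)$ and $H^s(\OS)$ are written $\|\cdot\|_{s,F}$ and $\|\cdot\|_{s,S}$. The space $\cH^s$ consists of the functions on $\Omega$ with $\|f\|_s^2=\|f\|_{s,F}^2+\|f\|_{s,S}^2<\infty$. Put $z_F=z|_\OF$, $V^0=L^2(\Omega)$ and, for $s=1,\dots,4$,
\[
V^s=H^1_0(\Omega)\cap\cH^s,\qquad V^s_S=\{z\in V^s:z_F=0\},\qquad V^s_F=\{z_F:z\in V^s\}.
\]
Let $Y^1=H^{-1}(\Omega)$ and $Y_F=(V^1_F)^*\subset Y^1$. For $s\ge2$, let $Y^s$ be the space of functionals $\phi\mapsto\int_\Omega f\cdot\phi+\int_\Gamma g\cdot\phi$ with $f\in\cH^{s-2}$ and $g\in H^{s-3/2}(\Gamma)$.

The algebra $\cH^3$ acts on $\cH^{s-1}$ by multiplication. Hence, on a small ball $U\subset V^4$ around $0$, the maps
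\[
\cV':U\to Y^4,\qquad \cA,\cB:U\to L(V^s,Y^s)\quad(1\le s\le4)
\]
are smooth with bounded derivatives. We shrink $U$ when necessary. For $\xi\in U$, the map $X$ is a bi-Lipschitz homeomorphism of $\Omega$, so no contact occurs.

Fix an integer $N\ge8$ and set $s_j=\min\{4,N+1-j\}$. With $\xi^{(j)}=\partial_t^j\xi$, define
\[
\cN(t)=\sum_{j=0}^{N+1}\|\xi^{(j)}(t)\|_{s_j}.
\]
A \emph{solution} on $[0,T]$ is a $U$-valued solution of \eqref{eq} with
\[
\xi\in C^N(V^1)\cap C^{N+1}(V^0),\qquad \xi_F^{(N+1)}\in L^2(V^1_F),\qquad \sup_{[0,T]}\cN<\infty .
\]
Solutions belong to $C^{N-4}(V^4)$ and are therefore classical in each phase. Each $\xi^{(j)}$ is weakly continuous in $V^{s_j}$, so bounds on $\cN$ that hold almost everywhere hold at all times.

Data $d=(\xi_0,\dots,\xi_{N+1})\in\prod_jV^{s_j}$ are \emph{compatible} if \eqref{eq} and its first $N-1$ formal time derivatives hold when $\xi^{(j)}$ is replaced by $\xi_j$. They are then determined by $\xi_0$ and $\xi_1$. We set $|d|=\sum_j\|\xi_j\|_{s_j}$. For instance, all small $\xi_0,\xi_1\in C_c^\infty(\OS\cup\OF)$ generate compatible data. The derivatives of a solution are compatible at every time.

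\begin{thm}\label{local}
There are $\eps_0>0$ and $C_0\ge1$ such that, for compatible data with $|d|\le\eps_0$, equation \eqref{eq} has a solution on $[0,1]$ with $\cN\le C_0|d|$. Solutions are unique on every interval.
\end{thm}

\begin{proof}
\textbf{Step 1: The problem without inertia.}
Fix an extension operator $\mathcal E:V^s_F\to V^s$ that does not depend on $s$. Korn's inequality and \eqref{clamp}, applied to $z-\mathcal Ez_F$, give for $\zeta\in U$
\begin{equation}\label{gard}
\la\cB(\zeta)z,z\ra\ge c\|z\|_{1,F}^2,\qquad \la\cA(\zeta)z,z\ra\ge c\|z\|_1^2-C\|z\|_{1,F}^2 .
\end{equation}
The operator
\[
\mathcal T(\zeta):V^s_S\times V^s_F\to Y^s,\qquad (w,y)\mapsto\cA(\zeta)w+\cB(\zeta)y,
\]
is an isomorphism for $1\le s\le4$. Indeed, for $\zeta=0$ one first solves a Dirichlet problem for $w$ in $\OS$. Then one solves for $y$ in $\OF$, with a Neumann condition on $\Gamma$ (Theorem~\ref{ell}). Small $\zeta$ follow by perturbation. Thus $\cB(\zeta)\dot z+\cA(\zeta)z=g$ is equivalent to
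\begin{equation}\label{ode}
(z-\mathcal Ez_F,\ \dot z_F)=\mathcal T(\zeta)^{-1}\big(g-\cA(\zeta)\mathcal Ez_F\big).
\end{equation}
The second component is a linear ordinary differential equation in each space $V^s_F$. Consequently, if $\zeta\in C^4([0,1];U)$, $z(0)\in V^4$ and $i\le2$, then
\begin{equation}\label{gain}
g\in W^{i,\infty}(Y^s)\quad\Longrightarrow\quad z\in W^{i,\infty}(V^s),
\end{equation}
with the corresponding estimate.

\textbf{Step 2: The linear problem.}
Let $\zeta$ be small in $C^4([0,1];V^4)$ and consider
\begin{equation}\label{lin}
\varrho\ddot z+\cB(\zeta)\dot z+\cA(\zeta)z=f=f_1+f_2.
\end{equation}
Assume $f_1\in W^{4,\infty}(Y^1)$, $f_2\in W^{3,\infty}(Y_F)$ and $f\in W^{i,\infty}(Y^{4-i})$ for $i\le2$. Let $z_i\in V^{4-i}$, $0\le i\le4$, satisfy \eqref{lin} and its first two derivatives at $t=0$.

Differentiate \eqref{lin} formally three times. Regard $y=z^{(3)}$ as the unknown, and write $z,\dot z,\ddot z$ as Taylor polynomials plus integrals of $y$. The additional terms $\cA^{(i)}z^{(3-i)}$ and $\cB^{(i)}z^{(4-i)}$, $1\le i\le3$, lie in $W^{1,1}(Y^1)$ and $L^2(Y_F)$, respectively. They depend on $y\in C(V^1)$ with a small Lipschitz constant. Theorem~\ref{lions} and a contraction argument thus give $y\in C(V^1)\cap C^1(V^0)$ with $\dot y_F\in L^2(V^1_F)$. By compatibility, $z$ solves \eqref{lin}.

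Now apply \eqref{gain} to $g=f-\varrho\ddot z$ with $(i,s)=(2,2),(1,3),(0,4)$, in this order. We obtain $z^{(i)}\in L^\infty(V^{4-i})$ for $0\le i\le4$, with norms bounded by those of $f_1,f_2,f$ and the $z_i$.

\textbf{Step 3: The nonlinear terms.}
For $1\le k\le N$, the $k$-th derivative of \eqref{eq} is
\begin{equation}\label{eqk}
\varrho\ddot z+\cB(\xi)\dot z+\cA(\xi)z=-P_k(\xi)-Q_k(\xi),\qquad z=\xi^{(k)},
\end{equation}
where $P_k$ comes from $\cV'$ and $Q_k$ from $\cB$. Write $\partial\xi=(\xi,\nabla\xi)$. A \emph{term of order $m$} is a functional
\begin{equation}\label{term}
\phi\mapsto\int_\Omega b(x,\partial\xi)\big[\partial\xi^{(j_1)},\dots,\partial\xi^{(j_r)},\partial\phi\big],\qquad r\ge2,\quad j_i\ge1,\quad\sum_i j_i=m,
\end{equation}
where $b$ is a multilinear form with smooth coefficients in each phase. Then $\partial_t^iP_k$ is a finite sum of terms of order $k+i$. Likewise $\partial_t^iQ_k$ is a finite sum of terms of order $k+i+1$ with $b=0$ in $\OS$.

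If $m\le N+2-s$, then all $j_i\le N+1-s$, and all but one are at most $N-4$. Hence, for $\cN\le1$,
\begin{equation}\label{quad}
\text{terms of order }m\le N+2-s\text{ are bounded in }Y^s\text{ by }C\cN^2 .
\end{equation}
The derivative $\xi^{(N+1)}$ does not enter this bound.

\textbf{Step 4: The fixed point.}
Let $k=N-3$ and $\delta=C_0|d|$. Let $\mathcal S$ be the set of $\zeta$ with $\sum_{j\le N}\|\zeta^{(j)}\|_{L^\infty(0,1;V^{s_j})}\le\delta$ and $\zeta^{(j)}(0)=\xi_j$ for $j<N$. By weak-$*$ compactness, $\mathcal S$ is complete in the metric of $C^k(V^1)$.

The set $\mathcal S$ is not empty if $C_0$ is large. To see this, extend the two restrictions of a function to $\R^3$, which defines $\iota:V^s\to H^s(\R^3)\times H^s(\R^3)$. Restricting, and correcting the traces by harmonic functions, gives a left inverse $\pi$ that is bounded for $1\le s\le4$. If $\chi\in C_c^\infty(\R)$ equals $1$ near $0$, then by Plancherel's theorem
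\[
\sum_{j\le k}\frac{t^j}{j!}\xi_j+\sum_{j=N-2}^{N-1}\frac{t^j}{j!}\,\pi\,\chi\big(t\sqrt{1-\Delta}\big)\,\iota\xi_j\in\mathcal S .
\]

Given $\zeta\in\mathcal S$, solve \eqref{lin} with $f_1=-P_k(\zeta)$, $f_2=-Q_k(\zeta)$ and $z_i=\xi_{k+i}$. Step 2 applies by \eqref{quad}. Define $\xi$ by $\xi^{(k)}=z$ and $\xi^{(j)}(0)=\xi_j$ for $j<k$. Then
\[
\sum_{j\le N+1}\|\xi^{(j)}\|_{L^\infty(V^{s_j})}\le C(|d|+\delta^2)\le\delta
\]
if $C_0$ is large and $\eps_0$ is small.

For two inputs $\zeta,\tilde\zeta$, the difference $z-\tilde z$ solves \eqref{lin} with zero data. The gradients of $\tilde z$, $\dot{\tilde z}$ and of $\zeta^{(j)},\tilde\zeta^{(j)}$, $j\le k$, are $O(\delta)$ in $L^\infty$. The right-hand side therefore satisfies
\[
\|f_1\|_{W^{1,1}(Y^1)}+\|f_2\|_{L^2(Y_F)}\le C\delta\|\zeta-\tilde\zeta\|_{C^k(V^1)} .
\]
By Theorem~\ref{lions}, $\zeta\mapsto\xi$ is a contraction. Its fixed point solves \eqref{eqk}, and by compatibility it solves \eqref{eq}.

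For two solutions with the same data, subtract the equations \eqref{eqk} with $k=1$. Then $\|f_1\|_{Y^1}\le C\|\xi-\tilde\xi\|_1$ and $\|\dot f_1\|_{Y^1}+\|f_2\|_{Y_F}\le C(\|\xi-\tilde\xi\|_1+\|v-\tilde v\|_1)$. Uniqueness follows from \eqref{id} and Gronwall's lemma.
\end{proof}

\section{Global existence and long-time behaviour}\label{secmain}

Let $A_0=D^2W(x,0)$, and let $\bD G=(\tr G)I-G^T$ be the derivative of $\Cof$ at $I$. In $\OS$, the linearized elastic operator is $\cL_0w=-\Div(A_0\nabla w)+D^2\Phi(x,0)w$.

\begin{defn}\label{good}
The equilibrium is \emph{good} if \eqref{clamp} and the following two conditions hold.
\begin{itemize}
\item[(G1)] For some constant $k_0$, the form
\[
a_S(w,\phi)=\int_\OS(A_0+\bar p\,\bD)\nabla w:\nabla\phi+k_0\,w\cdot\phi
\]
is coercive on $H^1(\OS)$.
\item[(G2)] There are a smooth vector field $h$ and a smooth function $h_0$ on $\overline\OS$, and $c>0$, such that $\frac12\Div(\varrho h)-\varrho h_0\ge c$ and
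\[
\int_\OS\cL_0w\cdot\big((h\cdot\nabla)w+h_0w\big)\ge c\|w\|_{1,S}^2\qquad\text{for }w\in C_c^\infty(\OS).
\]
\end{itemize}
\end{defn}

Condition (G1) is the usual ellipticity of the traction problem under pressure. Condition (G2) prevents inhomogeneities of the material from trapping waves inside the body. It involves only compactly supported $w$, and there is no sign condition on $h\cdot n$. For a homogeneous body it holds in every shape. All three conditions persist under $C^1$-small changes of $A_0$, $\varrho$, $\bar p$ and $D^2\Phi(\cdot,0)$; for (G2) see \eqref{rellich}.

\begin{thm}\label{main}
Let the equilibrium be good. There is $N_0$ such that for every $N\ge N_0$ the following holds with suitable $\eps,\alpha,\beta,C>0$.
\begin{itemize}
\item[a)] Suppose that $0$ is a local minimizer of $\cV$ in $V^4$, not necessarily strict. Then all compatible data with $|d|\le\eps$ have a unique global solution, and $\cN(t)\le C|d|^{2\beta}$ for $t\ge0$. There is $\xi_\infty\in U$ with $\cV'(\xi_\infty)=0$ and $\cV(\xi_\infty)=\cV(0)$ such that
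\[
\|\xi(t)-\xi_\infty\|_4+\|\dot\xi(t)\|_4+\|\ddot\xi(t)\|_4\le C(1+t)^{-\alpha}.
\]
\item[b)] Suppose that $0$ is not a local minimizer. Then there are compatible data with arbitrarily small $|d|$ whose solution exists up to a time $T$ at which $\|\xi(T)\|_{L^2(\OS)}\ge\eps$.
\end{itemize}
\end{thm}

The numbers $N_0$, $\alpha$ and $\beta$ depend on a {\L}ojasiewicz exponent of the equilibrium and are not explicit in general.

\begin{cor}\label{cor}
Let $\Psi=0$, and let $\Phi=0$, $\varrho$ be constant and $W=W(G)$ in $\OS$. Suppose that $\widetilde W(G)=W(G)+\bar p\det(I+G)$ has a local minimum at $0$, with $D^2\widetilde W(0)G:G\ge c|G+G^T|^2$. Then the conclusion of Theorem~\ref{main}\,a) holds for every shape of $\OS$.

Suppose in addition that $W$ is frame indifferent and $\OS$ is connected. Then $W$ and $p$ need only be smooth, and $\alpha\to\infty$ as $N\to\infty$. In the limit state the solid is rigidly displaced and the fluid has density $\bar\rho$.
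\end{cor}

If the pressure is measured from its equilibrium value, so that $\bar p=0$, the first part covers the linear Lam\'e solid. The second part covers the Saint Venant--Kirchhoff, compressible neo-Hookean and Ogden solids with positive shear and bulk moduli.

\begin{example}
In Corollary~\ref{cor}, add the load $\Phi=\pm|z|^4$ in $\OS$. Both signs give good equilibria with the same nonnegative second variation. The plus sign gives a minimizer, which is stable. For the minus sign, use the flow of a compactly supported divergence-free field that is constant near $\overline\OS$. It translates the body by a small vector $b$ and gives $\cV=-|b|^4|\OS|$. This equilibrium is unstable.
\end{example}

\section{Estimates on long time intervals}\label{secest}

In this section the equilibrium is good, and $\xi$ is a solution on $[0,T]$ with data $d$, where $T\ge1$ is an integer. We assume
\begin{equation}\label{small}
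\delta:=\sup_{[0,T]}\cN\le\delta_0
\end{equation}
for a sufficiently small $\delta_0\le1$. Constants, including $\delta_0$, may depend on $N$ but not on $T$ or $\xi$. The length of the trajectory is measured by
\[
\Lambda=\sum_{i=1}^T\Lambda_i,\qquad\Lambda_i=\sup_{[i-1,i]}\|v\|_4 .
\]

\begin{prop}\label{high}
We have $\delta\le C(|d|+\Lambda)$.
\end{prop}

\begin{proof}
In a term \eqref{term} of order at most $N+1$, at most $N-1$ time derivatives fall on the factors $\partial v$. Apply \eqref{moser} to $\partial v(\cdot,x)$ on $[i-1,i]$ with $m=N-1$, and take the $L^2$ norm in $x$. For $1\le k\le N$ this gives
\[
\|\dot P_k\|_{L^2(i-1,i;Y^1)}+\|Q_k\|_{L^2(i-1,i;Y_F)}\le C\Lambda_i\delta .
\]
Moreover $\|P_k\|_{Y^1}\le C\delta^2$ and $\|\partial_t\cA(\xi)\|_{L(V^1,Y^1)}\le C\|v\|_4$. Put $I_k=\int_0^T\|\xi^{(k)}\|_{1,F}^2\,dt$. The identity \eqref{id} for \eqref{eqk}, together with \eqref{gard} and Young's inequality, yields
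\[
\sup_{[0,T]}\big(\|\xi^{(k+1)}\|_0^2+\|\xi^{(k)}\|_1^2\big)+I_{k+1}\le C\Big(|d|^2+\delta^3+\delta^2\Lambda+\sup_{[0,T]}\|\xi^{(k)}\|_{1,F}^2\Big).
\]
The last supremum is at most $|d|^2+2(I_kI_{k+1})^{1/2}$, and $I_1\le\Lambda^2$. By induction on $k$, the left-hand side is at most $CR^2$, where $R=|d|+\Lambda+\delta^{3/2}$.

Clearly $\|\xi\|_4+\|v\|_4\le CR$. For $2\le s\le4$ and $1\le k\le N+1-s$, equations \eqref{ode}, \eqref{eqk} and \eqref{quad} give
\[
\|\xi^{(k)}\|_s+\|\xi^{(k+1)}\|_{s,F}\le C\big(\|\xi^{(k)}\|_{s,F}+\|\xi^{(k+2)}\|_{s-2}+\delta^2\big).
\]
Use induction on $s$ and, for each $s$, on $k$. This shows $\delta\le CR$, and $\delta^{3/2}$ is absorbed.
\end{proof}

It remains to estimate $\Lambda$. Let $\omega>0$ be smaller than the decay rates found in the proofs of Lemmas~\ref{solid} and \ref{relax}. Define
\begin{equation}\label{M}
M(t)^2=e^{-2\omega t}|d|^2+\int_0^te^{-2\omega(t-t')}\la\cB(\xi)v,v\ra(t')\,dt' .
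\end{equation}
By \eqref{small}, $M\le C$. For the rest of this section we fix $t\in[1,T]$, write $M=M(t)$, and set
\[
[f]_s=\sup_{0\le t'\le t}e^{-\omega(t-t')}\|f(t')\|_s .
\]
The brackets $[f]_{s,F}$, $[f]_{s,S}$ and $[f]_{Y^4}$ are defined in the same way.

\begin{thm}\label{obs}
Let $\tau=1-3/(N-4)$ and $\kappa=\tau^5/(4-3\tau^4)$. Then
\[
[v]_4+[\dot v]_4\le CM^\kappa .
\]
\end{thm}

Note that $0<\kappa<1$ and that $\kappa\to1$ as $N\to\infty$. The proof uses two lemmas. The first controls the solid by its Cauchy data. Fix a bounded right inverse of the trace map $H^2(\OS)\to H^{3/2}(\Gamma)\times H^{1/2}(\Gamma)$, and let $\ell$ be its value at the traces $(v,\partial_nv)$ of $v|_\OS$.

\begin{lem}\label{solid}
We have $[\ell]_{2,S}\le C([v]_{2,F}+[\dot v]_{2,F})$ and $[v]_{0,S}\le C(M+[\ell]_{2,S}+[\ddot\ell]_{2,S})$.
\end{lem}

\begin{proof}
Let $A=D^2W(x,\nabla\xi)$. Differentiating the balance of forces on $\Gamma$ in time shows that the traction $(A\nabla v|_\OS)n$ is bounded in $H^{1/2}(\Gamma)$ by $C(\|v\|_{2,F}+\|\dot v\|_{2,F})$. The trace of $v$ and its tangential derivatives are the same from both sides. By \eqref{clamp}, $A_0$ is strongly elliptic in $\overline\OS$, so the matrix $b\mapsto(A(b\otimes n))n$ has a $C^1$ inverse on $\Gamma$. Solving for $\partial_nv$ proves the first estimate.

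In $\OS$ we have $\varrho\ddot v+\cL v=0$, where $\cL w=-\Div(A\nabla w)+D^2\Phi(x,\xi)w$. Thus $w=v-\ell\in C^2(H^2_0(\OS))$ solves
\[
\varrho\ddot w+\cL w=g,\qquad\|g\|_{0,S}\le C(\|\ell\|_{2,S}+\|\ddot\ell\|_{2,S}).
\]
Put $Zw=(h\cdot\nabla)w+h_0w$. As $A$ is symmetric and $w\in H^2_0(\OS)$,
\begin{equation}\label{rellich}
\int_\OS\cL w\cdot Zw=\int_\OS A\nabla w:\big(\nabla w\nabla h+\nabla(h_0w)\big)-\tfrac12\sum_i\partial_i(h_iA)\nabla w:\nabla w+D^2\Phi\,w\cdot Zw .
\end{equation}
Since $H^3(\OS)\subset C^1(\overline\OS)$, we have $\|A-A_0\|_{C^1}+\|\dot A\|_{L^\infty}\le C\delta$, and likewise for $D^2\Phi$. Hence \eqref{clamp} and (G2) remain valid for $\cL$. Set
\[
E_S=\tfrac12\int_\OS\varrho|\dot w|^2+\cL w\cdot w,\qquad F_S=\int_\OS\varrho\dot w\cdot Zw .
\]
Then $E_S$ is equivalent to $\|\dot w\|_{0,S}^2+\|w\|_{1,S}^2$, and $|F_S|\le CE_S$. Furthermore
\begin{align*}
\dot E_S&\le C\delta E_S+C\|g\|_{0,S}E_S^{1/2},\\
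\dot F_S&=\int_\OS(g-\cL w)\cdot Zw-\big(\tfrac12\Div(\varrho h)-\varrho h_0\big)|\dot w|^2\le-cE_S+C\|g\|_{0,S}E_S^{1/2}.
\end{align*}
Fix $c_1>0$ so small that $\tilde E=E_S+c_1F_S$ is equivalent to $E_S$. For small $\delta_0$ we get $\frac{d}{dt}\tilde E\le-c\tilde E+C\|g\|_{0,S}^2$. Since $\tilde E(0)\le C|d|^2$, integration gives the second estimate.
\end{proof}

The second lemma recovers spatial regularity, although neither the density nor the interface is smoothed by the flow. With the bulk modulus $k_F=\bar\rho\,p'(\bar\rho)>0$, define
\[
\la\cA_*z,\phi\ra=\int_\OF k_F\Div z\,\Div\phi+a_S(z,\phi).
\]
In $\OF$ we have $A_0G=k_F(\tr G)I-\bar p\,\bD G$. So, up to terms without derivatives, $\la(\cA_*-\cA_0)z,\phi\ra$ equals $\int_\Omega\bar p\,\bD\nabla z:\nabla\phi$. As $\Div\bD\nabla z=0$ in the distributions on $\Omega$, this integral is $-\int_\Omega\phi\cdot(\bD\nabla z)\nabla\bar p$. Consequently
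\begin{equation}\label{lower}
\|(\cA_*-\cA_0)z\|_{0}\le C\|z\|_1,\qquad\|(\cA_*-\cA_0)z\|_{Y^4}\le C\|z\|_3 .
\end{equation}

\begin{lem}\label{relax}
If $z\in C^1([0,t];V^4)$ solves $\cB_0\dot z+\cA_*z=f$, then
\[
[\Div z]_{3,F}+[z]_{4,S}+[\dot z]_{4,F}\le C\big(e^{-\omega t}\|z(0)\|_4+[f]_{Y^4}\big).
\]
\end{lem}

\begin{proof}
Let
\[
\cZ=\Big\{(b,g)\in H^3(\OF)\times H^{7/2}(\Gamma):\int_\OF b+\int_\Gamma g\cdot n=0\Big\}.
\]
The map $\Pi y=(\Div y,y|_\Gamma)$ sends $V^4_F$ into $\cZ$. For $\eta=(b,g)\in\cZ$, let $w_g\in H^4(\OS)$ have trace $g$ and satisfy $a_S(w_g,\cdot)=0$ on $H^1_0(\OS)$. Define $f_\eta\in Y^4\cap Y_F$ and $y_\eta\in V^4_F$ by
\[
\la f_\eta,\phi\ra=\int_\OF k_Fb\Div\phi+a_S(w_g,\phi),\qquad\cB_0y_\eta=-f_\eta .
\]
Then $\Theta\eta=\Pi y_\eta$ is a bounded operator on $\cZ$.

Take $\eta=(b,g)=\Pi z_F$. The function $w=z|_\OS-w_g$, extended by zero, lies in $V^4_S$, and $\cA_*w+\cB_0(\dot z_F-y_\eta)=f$. Solving first for $w$, as for $\mathcal T(0)$, we find
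\[
\|z-w_g\|_{4,S}+\|\dot z-y_\eta\|_{4,F}\le C\|f\|_{Y^4},\qquad\text{so}\qquad\|\dot\eta-\Theta\eta\|_\cZ\le C\|f\|_{Y^4}.
\]
The lemma follows from Duhamel's formula if $e^{t\Theta}$ decays exponentially. As $\Theta$ is bounded, it suffices to solve $(\lambda-\Theta)\eta=\eta'$ uniquely, for $\operatorname{Re}\lambda\ge0$ and $\eta'$ in the complexification of $\cZ$.

Let $\lambda\ne0$. Extend $y_\eta$ to $y\in V^4$ by $w_{y_\eta|_\Gamma}$. Then the equation is equivalent to
\[
(\lambda\cB_0+\cA_*)y=-f_{\eta'},\qquad\lambda\eta=\eta'+\Pi y_F .
\]
The forms of $\cB_0$ and $\cA_*$ are nonnegative and their sum is coercive on $V^1$. Hence $e^{-i(\arg\lambda)/2}(\lambda\cB_0+\cA_*)$ is coercive, and Theorem~\ref{ell} gives a unique solution $y\in V^4$.

Let $\lambda=0$. The equation for $\eta=(b,g)$ now says that some $y\in V^4_F$ satisfies
\[
\Div\big(\bS(\nabla y)+k_FbI\big)=0,\quad\Pi y=-\eta',\quad a_S(w_g,\phi)=\int_\Gamma\big(\bS(\nabla y)n+k_Fbn\big)\cdot\phi
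\]
for all $\phi\in H^1(\OS)$. The first two conditions form a Stokes problem. By Theorem~\ref{stokes} they determine $y$, and they determine $k_Fb\in H^3(\OF)$ up to a constant. The third is a Neumann problem and determines $w_g\in H^4(\OS)$. So $(b,g)$ is determined up to a multiple of $(1/k_F,\varphi|_\Gamma)$, where $a_S(\varphi,\phi)=\int_\Gamma n\cdot\phi$ for all $\phi$. This $\varphi$ is the analogue of $\varphi_N$ in \cite{DL}. Since
\[
\int_\OF\frac1{k_F}+\int_\Gamma\varphi\cdot n=\int_\OF\frac1{k_F}+a_S(\varphi,\varphi)>0,
\]
exactly one of these pairs lies in $\cZ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{obs}]
\textbf{Step 1: From $H^2$ to $H^4$.}
In $\OF$ let
\begin{equation}\label{q}
q=\psi'(\varrho/J)+\Psi\circ X-\mu,
\end{equation}
where the number $\mu$, which depends on time, is chosen so that $\int_\OF q=0$. With $\mathbb T=\bS(\nabla v\,\nabla X^{-1})\Cof\nabla X$, the momentum equation is $\varrho\dot v+\varrho\nabla X^{-T}\nabla q=\Div\mathbb T$. Poincar\'e's inequality gives
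\begin{equation}\label{qest}
\|q\|_{s-1,F}\le C(\|\dot v\|_{2,F}+\|v\|_{s,F}),\qquad s=3,4.
\end{equation}
Rewrite the same equation as
\[
-\Div\bS(\nabla v)+\nabla(\varrho q)=-\varrho\dot v+q\nabla\varrho+\varrho(I-\nabla X^{-T})\nabla q+\Div(\mathbb T-\bS(\nabla v)).
\]
By \eqref{qest} and Theorem~\ref{stokes},
\[
\|v\|_{4,F}\le C\big(\|\Div v\|_{3,F}+\|v\|_{4,S}+\|\dot v\|_2+\|v\|_3+\delta\|v\|_4\big).
\]
Next, \eqref{eqk} with $k=1$ and \eqref{lower} show that $\cB_0\dot v+\cA_*v=f$, with
\[
\|f\|_{Y^4}\le C\big(\|\ddot v\|_2+\|v\|_3+\delta\|v\|_4+\delta\|\dot v\|_{4,F}\big).
\]
Lemma~\ref{relax} now bounds $[v]_4+[\dot v]_{4,F}$. We absorb the terms with $\delta$, and use $[v]_3\le C[v]_2^{1/2}[v]_4^{1/2}$ and Young's inequality. The result is
\begin{equation}\label{24}
[v]_4\le C\big(M+[v]_2+[\dot v]_2+[\ddot v]_2\big).
\end{equation}

\textbf{Step 2: Interpolation.}
By \eqref{small}, $v$ is bounded in $W^{N-4,\infty}(V^4)$. Let $f$ be the image of $v$ under a fixed bounded linear map from $V^4$ to a Hilbert space, for example $f=\ell$. Each $t'\le t$ lies in a unit interval contained in $[0,t]$. Apply \eqref{interp} on that interval and use $e^{-\omega(t-t')}\le e^{-\tau\omega(t-t')}$. This gives
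\begin{equation}\label{time}
[f]+[\dot f]+[\ddot f]\le C[f]^\tau,\qquad [v]_{0,F}\le CM^\tau,
\end{equation}
where the second bound also uses \eqref{gard}.

Put $K=[v]_4+M$, so that $M\le K\le C$. Interpolation in space gives
\[
[v]_{2,F}\le C([v]_{0,F}K)^{1/2}\le C(MK)^{\tau/2}.
\]
Lemma~\ref{solid} and \eqref{time} then yield $[\ell]_{2,S}\le C(MK)^{\tau^2/2}$ and $[v]_0\le C(MK)^{\tau^3/2}$. Hence
\[
[v]_2\le C([v]_0K)^{1/2}\le C(MK^3)^{\tau^3/4}.
\]
By \eqref{24} and \eqref{time}, $K\le C(MK^3)^{\tau^4/4}$, that is, $K\le CM^{\tau^4/(4-3\tau^4)}$. A last application of \eqref{time} gives $[v]_4+[\dot v]_4\le CK^\tau\le CM^\kappa$.
\end{proof}

\section{Proof of the main result}\label{secproof}

Steps 1--6 prove Theorem~\ref{main}, and Step 7 proves Corollary~\ref{cor}.

\medskip\noindent\textbf{Step 1: A gradient inequality.}
We claim that there is $\theta\in[1/2,1)$, independent of $N$, such that solutions with \eqref{small} satisfy
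\begin{equation}\label{loj}
|E|^\theta\le C(\|v\|_4+\|\dot v\|_4).
\end{equation}
Relabelling the fluid particles does not change $\cV$, so $\cA_0$ is not Fredholm. We remove this degeneracy by duality. Let $\psi^*$ be the Legendre transform of $\psi$. It is analytic on the range of $\psi'$, with
\[
\psi^*(\psi'(\rho))=p(\rho),\qquad(\psi^*)'(\psi'(\rho))=\rho .
\]
By hydrostatic balance, $\bar\mu=\psi'(\bar\rho)+\Psi$ is constant in $\Omega$. For $(w,\mu)$ near $(0,\bar\mu)$ in $H^4(\OS)\times\R$, set
\begin{align*}
\cG(w,\mu)={}&\int_\OS W(x,\nabla w)+\Phi(x,w)+\psi^*\big(\mu-\Psi(x+w)\big)\det(I+\nabla w)\\
&+\mu\int_\OF\varrho-\int_\Omega\psi^*(\mu-\Psi).
\end{align*}
For $\xi\in U$, a change of variables and the Fenchel--Young inequality give
\begin{equation}\label{dual}
\cV(\xi)-\cG(\xi|_\OS,\mu)=\int_{X(\OF)}\psi(\rho)+\psi^*(\mu-\Psi)-\rho(\mu-\Psi)\ge0 .
\end{equation}

Write $X=\mathrm{Id}+w$ in $\OS$. The derivative $\cG'$ has an interior, a boundary and a scalar component:
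\begin{gather*}
-\Div DW(x,\nabla w)+D\Phi(x,w),\qquad DW(x,\nabla w)n+\psi^*(\mu-\Psi\circ X)\Cof(\nabla X)n,\\
\int_\OF\varrho-\int_{\Omega\setminus X(\OS)}(\psi^*)'(\mu-\Psi).
\end{gather*}
As $H^3(\OS)$ is an algebra, $\cG'$ is analytic with values in $\widetilde{\mathcal X}=H^2(\OS)\times H^{5/2}(\Gamma)\times\R$. Its linearization at $(0,\bar\mu)$ is a compact perturbation of the direct sum of the Neumann problem for $a_S$ and the identity of $\R$. By (G1) and Theorem~\ref{ell}, it is Fredholm of index zero.

Now let $w=\xi|_\OS$ for a solution $\xi$, and take $\mu$ from \eqref{q}. Then $|\mu-\bar\mu|\le C\delta$. The vector $\Cof(\nabla X)n$ contains only tangential derivatives, so it is the same on both sides of $\Gamma$. By \eqref{sys}, the three components of $\cG'$ are therefore
\[
-\varrho\dot v,\qquad\mathbb Tn+\big(\psi^*(\mu-\Psi\circ X)-\psi^*(\mu-\Psi\circ X+q)\big)\Cof(\nabla X)n,\qquad\int_{X(\OF)}\rho-(\psi^*)'(\mu-\Psi).
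\]
The last one is $O(\|q\|_{0,F})$, and the integral in \eqref{dual} is $O(\|q\|_{0,F}^2)$. With $r=\|v\|_4+\|\dot v\|_4$, estimate \eqref{qest} gives
\[
\|\cG'(w,\mu)\|_{\widetilde{\mathcal X}}\le Cr,\qquad|E-\cG(w,\mu)|\le Cr^2 .
\]
In particular, the zero solution shows that $\cG$ and $\cG'$ vanish at $(0,\bar\mu)$. Theorem~\ref{LS} applies with the embedding $(w,\mu)\mapsto(w,0,\mu)$ and the $L^2$ pairings. It gives $|\cG(w,\mu)|^\theta\le Cr$, and \eqref{loj} follows.

\medskip\noindent\textbf{Step 2: The length of the trajectory.}
Let $\kappa$ be as in Theorem~\ref{obs} and put
\[
\gamma=\theta/\kappa>\tfrac12,\qquad\beta=1-\gamma(2-\kappa)<\kappa/2 .
\]
As $N\to\infty$, $\beta\to1-\theta$. We choose $N_0$ so that $\beta>0$ for $N\ge N_0$.

Assume \eqref{small} and $d\neq0$, and define $L=E+M^2$. By \eqref{energy} and \eqref{M},
\[
\dot L=-2\omega M^2<0 .
\]
For $t\ge1$, Theorem~\ref{obs} and \eqref{loj} give $|E|\le CM^{1/\gamma}$. Since $1/\gamma<2$ and $M\le C$, also $|L|^\gamma\le CM$. Consequently, for $t\ge1$,
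\begin{equation}\label{diff}
\dot L\le-c|L|^{2\gamma},\qquad M^\kappa=\frac{-\dot L}{2\omega M^{2-\kappa}}\le C(-\dot L)|L|^{\beta-1}.
\end{equation}
Let $R=|d|^2+\max\{-E(T),0\}$. The energy is nonincreasing, $|E(0)|\le C|d|^2$, and $M^2\le|d|^2+E(0)-E(T)$. So $|L|+M^2\le CR$ on $[0,T]$. As $|s|^{\beta-1}$ is integrable at $s=0$, \eqref{diff} gives $\int_1^TM^\kappa\,dt\le CR^\beta$.

By Theorem~\ref{obs}, $\Lambda_i\le CM(i)^\kappa$. Moreover $M(i)\le e^\omega M(t)$ for $t\in[i,i+1]$. Hence
\[
\Lambda\le CM(T)^\kappa+C\int_1^TM^\kappa\,dt\le CR^\beta .
\]
Proposition~\ref{high} now yields
\begin{equation}\label{key}
\sup_{[0,T]}\cN\le C\big(|d|^2+\max\{-E(T),0\}\big)^\beta .
\end{equation}
In words, a solution can leave the equilibrium only by releasing potential energy.

\medskip\noindent\textbf{Step 3: Convergence.}
Let $\xi$ be any global solution with $\cN\le\delta_0$ and $d\ne0$. Then $L$ is bounded. If $L$ became negative, \eqref{diff} would drive it to $-\infty$. So $L>0$, and \eqref{diff} gives $L(t)\le Ct^{-1/(2\gamma-1)}$ for $t\ge1$.

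Since $M\in L^2(0,\infty)$ and $|E|\le CM^{1/\gamma}$, the monotone function $E$ tends to $0$. Therefore
\begin{equation}\label{pos}
E(t)\ge0\qquad\text{for all }t\ge0,
\end{equation}
and $M^2\le L$. By Theorem~\ref{obs} and \eqref{diff}, for $t\ge1$,
\[
\|v(t)\|_4+\|\dot v(t)\|_4+\int_t^\infty\|v\|_4\,dt'\le CL(t)^\beta\le Ct^{-\alpha},\qquad\alpha=\frac\beta{2\gamma-1}.
\]
Thus $\xi(t)$ converges in $V^4$ at this rate. By \eqref{eq} and $E\to0$, its limit satisfies $\cV'(\xi_\infty)=0$ and $\cV(\xi_\infty)=0$.

\medskip\noindent\textbf{Step 4: Proof of a).}
Let $\delta_1=\min\{\eps_0,\delta_0/C_0\}$ and $0<|d|\le\delta_1$. Apply Theorem~\ref{local} at successive integer times. Either the solution is global with $\cN\le\delta_0$, or there is a first integer $T\ge1$ with $\cN(T)>\delta_1$. In the second case \eqref{small} holds on $[0,T]$. For small $|d|$, \eqref{key} then gives
\begin{equation}\label{exit}
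\cV(\xi(T))\le E(T)\le-c_2,
\end{equation}
with $c_2>0$ independent of $d$.

If $0$ is a local minimizer, we take $\delta_0$ so small that $\cV\ge0$ for $\|\xi\|_4\le\delta_0$. Then \eqref{exit} is impossible. Part a) follows from \eqref{key} and Step 3.

\medskip\noindent\textbf{Step 5: Compatible data with negative energy.}
We first show how to correct data that are almost compatible. Write the compatibility conditions as $\cC(d)=0$. Near $0$, the map $\cC:(V^4)^{N+2}\to(Y^4)^N$ is smooth, and
\[
\cC'(0)d=(\varrho\xi_{k+2}+\cB_0\xi_{k+1}+\cA_0\xi_k)_{0\le k<N}.
\]
Moreover, $\cC'(d)$ extends to an operator $(V^1)^{N+2}\to(Y^1)^N$ that depends continuously on $d\in(V^4)^{N+2}$.

By \eqref{gard}, $\cK(\lambda)=\lambda^2\varrho+\lambda\cB_0+\cA_0$ is coercive for large $\lambda$. It is then an isomorphism $V^s\to Y^s$. Fix distinct large numbers $\lambda_1,\dots,\lambda_N$. Given $f=(f_k)_{0\le k<N}$, solve the Vandermonde system $f_k=\sum_i\lambda_i^kg_i$ and set
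\[
\mathcal Rf=\Big(\sum_i\lambda_i^j\,\cK(\lambda_i)^{-1}g_i\Big)_{0\le j\le N+1}.
\]
This is a right inverse of $\cC'(0)$, bounded for both $s=1$ and $s=4$. For small $d\in(V^4)^{N+2}$, the implicit function theorem gives $f$ such that $\hat d=d+\mathcal Rf$ is compatible, and $\hat d\to0$ in $(V^4)^{N+2}$ as $d\to0$. From
\[
0=\cC(d)+f+\int_0^1\big(\cC'(d+s\mathcal Rf)-\cC'(0)\big)\mathcal Rf\,ds
\]
we also obtain
\begin{equation}\label{corr}
\|\hat d-d\|_{(V^1)^{N+2}}\le C\|\cC(d)\|_{(Y^1)^N}.
\end{equation}
Now suppose that $0$ is not a local minimizer. We find arbitrarily small compatible data with $E(0)<0$.

\emph{Case 1: the form of $\cA_0$ takes a negative value.} Let $\lambda>0$. Since $\lambda\cB_0+\cA_*$ is coercive, \eqref{lower} shows that $\cK(\lambda)$ becomes coercive when a multiple of $\varrho$ is added. Its lowest eigenvalue relative to $\varrho$ is continuous in $\lambda$, negative for small $\lambda$ and positive for large $\lambda$. So $\cK(\lambda)w=0$ for some $\lambda>0$ and $w\ne0$. Theorem~\ref{ell} gives $w\in V^4$, and \eqref{clamp} gives $w_F\ne0$.

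For $d=\eps'(\lambda^jw)_j$ we have $\cC(d)=O(\eps'^2)$. By \eqref{corr}, the energy of $\hat d$ is
\[
\frac{\eps'^2}2\Big(\lambda^2\int_\Omega\varrho|w|^2+\la\cA_0w,w\ra\Big)+o(\eps'^2)=-\frac{\eps'^2}2\lambda\la\cB_0w,w\ra+o(\eps'^2),
\]
which is negative for small $\eps'>0$.

\emph{Case 2: $\cA_0\ge0$.} Choose $\zeta_m\to0$ in $V^4$ with $\cV(\zeta_m)<0$, and fix $\eps'>0$. The operator $\cA_0-\eps'\Delta$ is coercive, hence an isomorphism $V^4\to Y^4$. For large $m$, the implicit function theorem gives $w_m\to0$ in $V^4$ with
\[
\cV'(w_m)=\eps'\Delta(w_m-\zeta_m).
\]
The functional $w\mapsto\cV(w)+\frac{\eps'}2\|\nabla(w-\zeta_m)\|_0^2$ is convex on a small ball in $V^4$ that does not depend on $m$. Its critical point $w_m$ minimizes it there. With $r_m=\|\nabla(w_m-\zeta_m)\|_0$, we conclude that
\[
\cV(w_m)<-\tfrac{\eps'}2r_m^2,\qquad\|\cV'(w_m)\|_{Y^1}\le\eps'r_m .
\]
For $d=(w_m,0,\dots,0)$ we have $\cC(d)=(\cV'(w_m),0,\dots,0)$. By \eqref{corr} and Taylor's formula, the energy of $\hat d$ is at most $\cV(w_m)+C\eps'^2r_m^2$, with $C$ independent of $\eps'$. This is negative if $\eps'\le1/(2C)$.

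\medskip\noindent\textbf{Step 6: Proof of b).}
By \eqref{pos}, the data from Step 5 cannot have a global solution with $\cN\le\delta_0$. By the alternative in Step 4, there is a time $T$ with \eqref{exit}. Then \eqref{dual} gives
\[
c_2\le-\cG(\xi(T)|_\OS,\bar\mu)\le C\|\xi(T)\|_{1,S}\le C\delta_0^{1/2}\|\xi(T)\|_{0,S}^{1/2}.
\]
This completes the proof of Theorem~\ref{main}.

\medskip\noindent\textbf{Step 7: Homogeneous bodies.}
In Corollary~\ref{cor}, $\bar p$ is constant and $A_0+\bar p\,\bD=D^2\widetilde W(0)$ in $\OS$. The form of $\bD$ vanishes on $H^1_0(\OS)$. So Korn's inequalities give \eqref{clamp} and (G1). For $h=x$ and $h_0=1$ we have $\frac12\Div(\varrho h)-\varrho h_0=\varrho/2$, and \eqref{rellich} equals $\frac12\int_\OS A_0\nabla w:\nabla w$. This is (G2).

Since $\int_\Omega J=|\Omega|$,
\[
\cV(\xi)+\bar p|\Omega|=\int_\OS\widetilde W(\nabla\xi)+\int_\OF\big(J\psi(\bar\rho/J)+\bar pJ\big).
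\]
The last integrand has derivative $\bar p-p(\bar\rho/J)$ in $J$, so it is minimal at $J=1$. Hence $0$ is a local minimizer, and Theorem~\ref{main}\,a) applies.

Finally let $W$ be frame indifferent and $\OS$ connected. Composing $\mathrm{Id}+w$ with a rigid motion changes neither $\cG$ nor the norm of $\cG'$. By polar decomposition we may thus assume that $w$ is small in $H^4(\OS)$, has mean zero, and has a symmetric mean gradient. Put $\mu'=\mu-\bar\mu$. When $\cG'$ is tested with $(w,-\mu')$, the mixed second derivatives cancel. By Korn's inequality,
\begin{align*}
\la\cG'(w,\mu),(w,-\mu')\ra&=\int_\OS D^2\widetilde W(0)\nabla w:\nabla w+(\psi^*)''(\bar\mu)|\OF|\,\mu'^2+o(\|w\|_{1,S}^2+\mu'^2)\\
&\ge c(\|w\|_{1,S}^2+\mu'^2).
\end{align*}
Therefore $|\cG|\le C(\|w\|_{1,S}^2+\mu'^2)\le C\|\cG'\|_{\widetilde{\mathcal X}}^2$. This gives $\theta=1/2$ and replaces Theorem~\ref{LS}, the only place where analyticity was used. As $N\to\infty$, both $\gamma$ and $\beta$ tend to $1/2$, so $\alpha\to\infty$. At $\xi_\infty$ we have $\cG'=0$ and $q=0$. Hence the solid is rigidly displaced, $\mu=\bar\mu$, and the density is $\bar\rho$. \qed

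\section{Appendix}

\subsection{Auxiliary estimates}
Let $I$ be a unit interval. The Gagliardo--Nirenberg inequalities give, for $i_1+\dots+i_r\le m$,
\begin{equation}\label{moser}
\big\||g^{(i_1)}|\cdots|g^{(i_r)}|\big\|_{L^2(I)}\le C\|g\|_{L^\infty(I)}^{r-1}\|g\|_{H^m(I)} .
\end{equation}
For functions with values in a Hilbert space and $\tau=1-3/(N-4)$,
\begin{equation}\label{interp}
\|f\|_{C^2(I)}\le C\|f\|_{H^3(I)}\le C\|f\|_{L^2(I)}^\tau\|f\|_{H^{N-4}(I)}^{1-\tau}.
\end{equation}

\begin{thm}[{\cite[Theorem 2]{FM}}]\label{LS}
Let $\mathcal X\subset\widetilde{\mathcal X}\subset\mathcal X^*$ be continuous embeddings of Banach spaces with $\la x,x\ra\ne0$ for $x\in\mathcal X\setminus\{0\}$. Let $\cG$ be a $C^2$ function near $x_0\in\mathcal X$ whose derivative is an analytic map into $\widetilde{\mathcal X}$. Suppose that $\cG'(x_0)=0$ and that $\cG''(x_0):\mathcal X\to\widetilde{\mathcal X}$ is Fredholm of index zero. Then there is $\theta\in[1/2,1)$ with $|\cG(x)-\cG(x_0)|^\theta\le C\|\cG'(x)\|_{\widetilde{\mathcal X}}$ near $x_0$.
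\end{thm}

\subsection{The linear elliptic and hyperbolic problems}

\begin{thm}[{see \cite[Chapter 4]{Mc}}]\label{ell}
Consider a second-order system in divergence form, with complex coefficients that are smooth up to the boundary in each of $\OS$ and $\OF$. If the real part of its form is coercive on $V^1$, it is an isomorphism $V^s\to Y^s$.

If the form is coercive on $H^1_0(\OS)$, $H^1(\OS)$ or $V^1_F$, then the corresponding Dirichlet, Neumann or mixed problem is uniquely solvable in $H^1$. For $s\ge2$, its solution is bounded in $H^s$ by the right-hand side in $H^{s-2}$, the Dirichlet data in $H^{s-1/2}$ and the Neumann data in $H^{s-3/2}$.
\end{thm}

\begin{thm}[{see \cite[Chapter I, \S2]{Te}}]\label{stokes}
For $f\in H^2(\OF)$ and $(b,g)\in\cZ$, the problem
\[
-\Div\bS(\nabla y)+\nabla\pi=f,\qquad\Div y=b,\qquad y|_\Gamma=g
\]
has a unique solution $(y,\pi)\in V^4_F\times H^3(\OF)/\R$, which depends continuously on the data.
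\end{thm}

\begin{thm}[{see \cite[Chapter 3, \S8]{LM} and \cite{St}}]\label{lions}
Let $\zeta\in C^1([0,T];U)$, $f_1\in W^{1,1}(Y^1)$, $f_2\in L^2(Y_F)$, and prescribe $z(0)\in V^1$ and $\dot z(0)\in V^0$. Then \eqref{lin} has a unique solution $z\in C(V^1)\cap C^1(V^0)$ with $\dot z_F\in L^2(V^1_F)$. It satisfies
\begin{equation}\label{id}
\frac d{dt}\Big(\tfrac12\int_\Omega\varrho|\dot z|^2+\tfrac12\la\cA z,z\ra-\la f_1,z\ra\Big)+\la\cB\dot z,\dot z\ra=\tfrac12\la\dot\cA z,z\ra-\la\dot f_1,z\ra+\la f_2,\dot z\ra .
\end{equation}
Its norm is bounded by the data, with a constant depending only on $T$ and $\|\zeta\|_{C^1(V^4)}$.
\end{thm}

This is the variational theory of damped second-order equations. By \eqref{gard}, the substitution $z=e^{\lambda t}\tilde z$ makes the elastic form coercive. Galerkin's method gives existence, and regularization in time as in \cite{St} gives continuity and \eqref{id}. The term $f_1$ is included by approximation with $L^2$-valued functions.

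\end{document}
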